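\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,cite,hyperref}
\usepackage[margin=1.0in]{geometry}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\p}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\hs}{\hat\sigma}
\newcommand{\be}{\mathbf{e}}
\newcommand{\lin}{\mathrm{lin}}
\newcommand{\TV}{\operatorname{TV}}

\begin{document}
\title[Supersonic flow past a slender projectile]{Steady supersonic Euler flows past a slender projectile and the Landau--Whitham law of the sonic boom}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
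We study three-dimensional steady supersonic flow past a slender projectile, that is, a pointed body of revolution with a cylindrical afterbody. The flow is governed by the axisymmetric full Euler equations, the incoming Mach number is any number greater than one, and the body may have corners. The main difficulty is that the geometric source term is neither small nor integrable. We develop a front tracking scheme in which this term produces new waves only at the level of the amplitude of the solution, and we control the amplitude by $L^1$-estimates for cylindrical waves. This gives a global entropy solution. We then prove that Whitham's nonlinearized $F$-function approximates the pressure in $L^1$, uniformly at all large distances $r$ from the axis. Finally, we show that the pressure signature converges to a symmetric $N$-wave of length proportional to $r^{1/4}$, and that the peak overpressure is asymptotic to a constant times $r^{-3/4}$. To leading order in the thickness of the body, the constant is the one predicted by Whitham in 1952.
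\end{abstract}
\maketitle

\section{Introduction}

This paper deals with the steady flow produced by a slender projectile in supersonic flight. Far from the flight path the disturbance is heard as a sonic boom. The linear theory of von K\'arm\'an and Moore \cite{KM} predicts that it keeps its shape and decays like $r^{-1/2}$ with the distance $r$ from the axis. Landau \cite{Landau} and Whitham \cite{W50} argued that cumulative nonlinear effects turn it instead into an $N$-wave of length $r^{1/4}$ and amplitude $r^{-3/4}$. Whitham \cite{W52} then gave a rule for computing the whole pressure signature from the shape of the body. This rule is the basis of sonic boom prediction. Its derivation is formal, and it presupposes a global flow in which shocks form, merge and decay.

The rigorous theory of supersonic flow past bodies of revolution has concentrated on cones, starting from the self-similar solution of Taylor and Maccoll \cite{TM,CF}. Local solutions near the tip of a pointed body were constructed by Chen \cite{Chen}. Global piecewise smooth potential flows past perturbed or curved infinite cones were obtained by Chen-Xin-Yin \cite{CXY}, Li-Witt-Yin \cite{LWY} and Hu-Zhang \cite{HZ}. Global solutions of bounded variation were obtained by Lien-Liu \cite{LL}, Wang-Zhang \cite{WZ} and Chen-Kuang-Zhang \cite{CKZ}, for isentropic or potential flows at large Mach number. These solutions stay close to a conical flow, and the leading shock does not decay. For conservation laws in one space dimension, which include plane supersonic flow, convergence to $N$-waves is known from Lax \cite{Lax} and Liu \cite{Liu77}, and the weakly nonlinear approximation was justified by DiPerna-Majda \cite{DM}; see also \cite{CXZ}. In three space dimensions, Ginsberg-Rodnianski \cite{GR} proved Landau's law for unsteady irrotational flows whose data already contain two shocks and are close to a spherical $N$-wave. To the best of our knowledge, neither the global existence of the flow past a projectile nor the Landau--Whitham law for it has been proved. We establish both for the full Euler equations.

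\subsection{Mathematical problems and main results}
Let $x$ be the axial coordinate. Steady axisymmetric flows of a polytropic gas without swirl satisfy
\begin{equation}\label{euler}
\begin{cases}
\p_x(r\rho u)+\p_r(r\rho v)=0,\\
\p_x\big(r(\rho u^2+p)\big)+\p_r(r\rho uv)=0,\\
\p_x(r\rho uv)+\p_r\big(r(\rho v^2+p)\big)=p,\\
\p_x(r\rho uB)+\p_r(r\rho vB)=0,
\end{cases}
\qquad B=\frac{u^2+v^2}{2}+\frac{\gamma p}{(\gamma-1)\rho},
\end{equation}
with velocity $(u,v)$, pressure $p$, density $\rho$ and $\gamma>1$. The sound speed is $c=\sqrt{\gamma p/\rho}$. The incoming state $(u_\infty,0,p_\infty,\rho_\infty)$ has Mach number $M_\infty=u_\infty/c_\infty>1$, and we put $\beta=\sqrt{M_\infty^2-1}$. The entropy $S=\log\big(p\rho^{-\gamma}/(p_\infty\rho_\infty^{-\gamma})\big)$ is required to satisfy
\begin{equation}\label{entropy}
\p_x(r\rho uS)+\p_r(r\rho vS)\ge0.
\end{equation}
The surface of the body is $r=\delta R(x)$, where $\delta>0$ is small and $R$ has the following properties.

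\smallskip
$(\mathbf H)$ $R$ is Lipschitz, $R'$ has bounded variation, $R=0$ for $x\le0$ and $R>0$ for $x>0$. Moreover, $R$ is linear on some interval $[0,x_0]$ with $x_0>0$, and constant for large $x$.

\smallskip
No convexity or monotonicity is assumed. Cone-cylinders and bodies with boat tails or with any finite number of corners are included.

\smallskip
\textbf{Problem 1.1.} Find an \emph{entropy solution} in $\{r>\delta R(x)\}$. By this we mean a bounded flow, of bounded variation on bounded sets, which satisfies \eqref{euler}--\eqref{entropy} in distributions, equals the incoming state for $x<0$, and whose trace on the body satisfies $v=\delta R'u$.

\begin{theorem}\label{thm1}
Let $\gamma>1$, $M_\infty>1$, $\alpha\in(\frac14,\frac12)$, and let $R$ satisfy $(\mathbf H)$. There are $\delta_0,C>0$, depending only on the incoming state, $\gamma$, $\alpha$ and $R$, such that for $0<\delta<\delta_0$ Problem 1.1 has an entropy solution with constant $B$, with $u>c$, and with
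\[
|u-u_\infty|+|v|+|p-p_\infty|\le C\delta^{1+\alpha}r^{-1/2},\qquad |S|\le C\delta^{1+\alpha}(1+r)^{-5/4}.
\]
\end{theorem}

Whitham's $F$-function and his constant are
\[
F(y)=\delta^2\int_{\xi<y}\frac{\mathrm d(RR')(\xi)}{\sqrt{y-\xi}},\qquad k_\infty=\frac{(\gamma+1)M_\infty^4}{\sqrt2\,\beta^{3/2}}.
\]
The function $F$ is integrable, and $a_0=\max_y\int_0^yF$ is a fixed positive multiple of $\delta^2$. Whitham's rule is that $p/p_\infty-1=\gamma M_\infty^2(2\beta r)^{-1/2}F(y)$ on the curves $x=\beta r-k_\infty F(y)\sqrt r+y$, with shocks inserted by the equal area construction. Equivalently, $F(y)$ is replaced by $\mathcal F(\sqrt r,x-\beta r)$, where $\mathcal F$ is the entropy solution of
\begin{equation}\label{burgers0}
\p_s\mathcal F-\tfrac12k_\infty\p_y(\mathcal F^2)=0,\qquad \mathcal F(0,\cdot)=F.
\end{equation}

\textbf{Problem 1.2.} Is Whitham's rule valid uniformly as $r\to\infty$?

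\begin{theorem}\label{thm2}
There are $r_*,C>0$, independent of $\delta$, such that the solution constructed in Theorem \ref{thm1} satisfies, for all $r\ge r_*$,
\begin{equation}\label{whitham}
\int_\R\Big|\frac{\sqrt{2\beta r}}{\gamma M_\infty^2}\,\frac{p(\beta r+y,r)-p_\infty}{p_\infty}-\mathcal F(\sqrt r,y)\Big|\dd y\le C\delta^2\big(\delta^\alpha+r^{-1/2}\big).
\end{equation}
\end{theorem}

Since $\|\mathcal F(s,\cdot)\|_{L^1}\ge a_0$ for all $s$, the relative error in \eqref{whitham} is $O(\delta^\alpha+r^{-1/2})$.

\smallskip
\textbf{Problem 1.3.} For a fixed body, does the exact flow obey the Landau--Whitham law?

\begin{theorem}\label{thm3}
For the solution constructed in Theorem \ref{thm1} there is $a>0$, with $|a-a_0|\le C\delta^{2+\alpha}$, such that as $r\to\infty$
\begin{equation}\label{Nwave}
r^{3/4}\,\frac{p(\beta r+r^{1/4}\zeta,r)-p_\infty}{p_\infty}\longrightarrow-\frac{\gamma\beta}{(\gamma+1)M_\infty^2}\,\zeta\,\mathbf 1_{\{\zeta^2<2k_\infty a\}}\quad\text{in }L^1(\mathrm d\zeta).
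\end{equation}
Moreover, for both choices of sign,
\begin{equation}\label{peak}
\lim_{r\to\infty}r^{3/4}\operatorname*{ess\,sup}_{x}\Big(\pm\frac{p(x,r)-p_\infty}{p_\infty}\Big)=\frac{2^{1/4}\gamma\,(M_\infty^2-1)^{1/8}}{\sqrt{\gamma+1}}\,\sqrt a .
\end{equation}
\end{theorem}

\begin{remark}
With $a_0$ in place of $a$, \eqref{peak} is the formula of \cite{W52}. Theorems \ref{thm2} and \ref{thm3} hold for every limit of our scheme. We do not prove uniqueness among all entropy solutions, and we do not claim that the flow has only two shocks. Bodies that close to a point at the rear are not covered.
\end{remark}

\subsection{Main difficulties and outline of the proof}
With $x$ as the evolution variable, \eqref{euler} is a hyperbolic system with a source of size $1/r$. At the level of wave strengths, this source couples outgoing and incoming waves with a non-integrable coefficient, which is not made small by $\delta$. Hence the theories for integrable or dissipative sources \cite{Liu79,DH} do not apply. In addition, the natural size of the weighted variation is $\delta^{3/2}$, whereas the far field has size only $\delta^2$. The proof has four steps.

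\emph{Step 1.} We prove $L^1$-estimates for the linearized equations outside the body, with measures as sources.

\emph{Step 2.} We construct approximate solutions which solve an ordinary differential equation in $r$ between fronts, as in \cite{Liu79,LL}. Our equation is neither the stationary nor the self-similar one. It is chosen so that an outgoing front sheds no incoming waves up to third order. New waves are then produced by the amplitude of the pressure, with the coefficient $r^{-2}$. Controlling the variation through an $L^1$-norm in this way is in the spirit of Dafermos's redistribution of damping \cite{Daf06}. Within a step the jumps are superposed linearly, as in LeVeque's method \cite{LeV}, and interactions are bounded by a weighted Glimm potential \cite{Glimm}.

\emph{Step 3.} We apply Step 1 to the difference between a limit of the scheme and the von K\'arm\'an--Moore solution. This gives the amplitude bound needed in Step 2, and so a global solution.

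\emph{Step 4.} The outgoing wave satisfies the entropy inequalities of the Burgers equation up to a finite measure. This yields \eqref{whitham} and \eqref{Nwave}. A one-sided estimate of the Oleinik and Glimm--Lax type \cite{GL} then gives \eqref{peak}.

\subsection{Organization of the paper}
Section 2 reformulates the problem, and Section 3 treats its linearization. The scheme is analyzed in Section 4. Theorems \ref{thm1}, \ref{thm2} and \ref{thm3} are proved in Sections 5, 6 and 7, respectively. The appendix contains the estimates for the linear and conical solutions.

Throughout, $\delta$ is small. The constants in $\lesssim$, $\asymp$ and $O(\cdot)$ depend only on the data listed in Theorem \ref{thm1}, and $X\lessapprox Y$ means $X\le C|\log\delta|^CY$. We set
\begin{equation}\label{eps}
\eps=\delta^{1+\alpha},\qquad\text{so that}\qquad \delta^{3/2}|\log\delta|^C\ll\eps\ll\delta,\qquad \eps^2\le\delta^{5/2}.
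\end{equation}

\section{Mathematical Formulation in Characteristic Variables}

\subsection{Characteristic form and elementary waves}
After a dilation we have $x_0=\beta$. Put $t=x/\beta$ and write the wall as $r=b(t)$. Multiplying $\delta$ by a fixed constant, we may assume that
\[
b(t)=\delta t\ \text{ on }[0,1],\qquad b\asymp\delta\ \text{ on }[1,\infty),\qquad b'=0\ \text{ on }(L,\infty),\qquad |b'|+\TV b'\lesssim\delta,
\]
where $L\ge1$ is fixed. Let $\Omega_T=\{1<t<T,\ r>b(t)\}$. In terms of the flow angle $\vartheta=\arctan(v/u)$, the wall condition is $\vartheta=\vartheta_b(t):=\arctan(b'(t+)/\beta)$.

We look for solutions with $B$ constant, so that the last equation of \eqref{euler} follows from the first. Near the incoming state, the other three form a strictly hyperbolic system with eigenvalues $\lambda_\pm=\beta\tan(\vartheta\pm\mu)$ and $\lambda_0=\beta\tan\vartheta$, where $\mu$ is the Mach angle. The acoustic fields $\pm$ are genuinely nonlinear, and the field $0$ is linearly degenerate. With $D_i=\p_t+\lambda_i\p_r$ and $\Lambda(p,S)=\cot\mu/(\rho(u^2+v^2))$, the characteristic form is
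\begin{equation}\label{char}
\Lambda D_\pm p\pm D_\pm\vartheta=-\frac{\beta\sin\mu\sin\vartheta}{r\cos(\vartheta\pm\mu)},\qquad D_0S=0 .
\end{equation}
The advantage of the pressure and the flow direction as unknowns is that they are continuous across contact discontinuities (cf. \cite{CF,GHKWX}).

Let $\varpi_\pm=\int_{p_\infty}^p\Lambda(p',0)\dd p'\pm\vartheta$. Put $w_-=\varpi_-$, and define $w_+$ as a function of $\varpi_+$ by
\begin{equation}\label{kappa}
\frac1{\lambda_+}\Big|_{\varpi_-=S=0}=1-\kappa w_+,\qquad \kappa=\frac{(\gamma+1)M_\infty^4}{4\beta^3}.
\end{equation}
In a simple wave, $\mathrm d(\vartheta+\mu)/\mathrm d\vartheta=(\gamma+1)M_\infty^2/(2\beta^2)$ at the incoming state. Hence $w_+=\varpi_++O(\varpi_+^2)$. Our unknown is $U=(w,S)=(w_+,w_-,S)$, and we write
\begin{equation}\label{PTheta}
P=\frac{w_++w_-}2=\frac{\beta(p-p_\infty)}{\gamma M_\infty^2p_\infty}+O(|w|^2),\qquad \Theta=\frac{w_+-w_-}2=\vartheta+O(|w|^2),\qquad W_\pm=r^{1/2}w_\pm .
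\end{equation}
By \eqref{char}, the system takes the form $U_t+A(U)U_r=G(U)/r$, where
\begin{equation}\label{AG}
A=\begin{pmatrix}A^\flat&0\\0&\lambda_0\end{pmatrix},\quad A^\flat(w,0)=\begin{pmatrix}\lambda_+&0\\0&\lambda_-\end{pmatrix},\quad G=(G_+,G_-,0),\quad G_\pm=-\Theta+O(|w||U|).
\end{equation}
At $U=0$ the eigenvalues are $\pm1$ and $0$.

We recall the standard facts on weak waves \cite{Lax,Bressan}. Let $\be_+,\be_-,\be_0$ be the coordinate vectors. An $i$-wave joins a lower state $U$ (smaller $r$) to an upper state $U+J_i(\sigma;U)$, where the strength $\sigma$ is the $i$-th component of $J_i$. We have $J_0=\sigma\be_0$ and $J_\pm=\sigma\be_\pm+E_\pm$, and a $\pm$-wave is a rarefaction if $\pm\sigma>0$. On $S=0$ the rarefaction curves are coordinate lines, and shock curves have second order contact with rarefaction curves. Therefore
\begin{equation}\label{E}
|E_\pm|+|\nabla_wE_\pm|\lesssim|\sigma|(|S|+\sigma^2),\qquad|\p_\sigma E_\pm|\lesssim|S|+\sigma^2,\qquad|\p_SE_\pm|\lesssim|\sigma|,
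\end{equation}
and the jump of $S$ is $O(|\sigma|^3)$. Moreover,
\begin{equation}\label{same}
J_i(\sigma;U)+J_i\big(\sigma';U+J_i(\sigma;U)\big)-J_i(\sigma+\sigma';U)=O\big(|\sigma\sigma'|(|\sigma|+|\sigma'|)\big),
\end{equation}
and the left side vanishes for two rarefactions. Let $s_i(\sigma;U)$ be the Rankine--Hugoniot speed for shocks and contacts, and the mean of the two values of $\lambda_i$ for rarefactions. In every case $s_i$ differs from this mean by $O(\sigma^2)$. Finally, the Riemann solution of a jump $J_i(\sigma;U)+e$ has strengths $\sigma\be_i+O(|e|)$.

\subsection{Building blocks}
Between fronts, the approximate solutions will satisfy $U_r=N/r$, where $N=(N_+(w),N_-(w),0)$. We take $N_+=(w_--3w_+)/4$, and we define $N_-$ by the linear ordinary differential equation
\begin{equation}\label{N}
\lambda_+\p_{w_+}N_-+\p_{w_+}(G_--\lambda_-N_-)=0,\qquad N_-(0,w_-)=-\tfrac34w_-,
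\end{equation}
with coefficients evaluated at $S=0$. Put
\[
M=G-AN,\qquad \Xi=(\nabla M)N-M-(\nabla N)M,\qquad d_i(\sigma;U)=s_i[N]+[M],
\]
where $[\,\cdot\,]$ is the jump across the wave $J_i(\sigma;U)$. The $S$-components of these three vectors are zero. A block evolves by $U_t=M/r$. The term $\Xi/r^2$ measures the failure of this evolution to preserve $U_r=N/r$, and $d_i/r$ is the rate of change of a jump between two blocks.

\begin{lemma}\label{lemN}
Along solutions of $U_r=N/r$,
\begin{equation}\label{block}
(r^{1/2}P)_r=O(r^{-1/2}|w|^2),\qquad (r\Theta)_r=O(|w|^2).
\end{equation}
Moreover, $|M|+|\Xi|\lesssim|P|+|w||U|$, and
\begin{equation}\label{drift}
\begin{gathered}
d_+=-\tfrac12\sigma\big(1+O(|U|+|\sigma|)\big)\be_++O\big(|\sigma|(|S|+\sigma^2)\big),\\
d_-=\tfrac12\sigma\be_-+O\big(|\sigma|(|U|+|\sigma|)\big),\qquad d_0=O(|\sigma||w|).
\end{gathered}
\end{equation}
\end{lemma}

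\begin{proof}
The functions $N,M,\Xi$ vanish when $w=0$. By \eqref{AG} and \eqref{N}, their linear parts at $U=0$ act on $w$ by the matrices
\[
\frac14\begin{pmatrix}-3&1\\1&-3\end{pmatrix},\qquad\frac14\begin{pmatrix}1&1\\-1&-1\end{pmatrix},\qquad\frac18\begin{pmatrix}-1&-1\\1&1\end{pmatrix}.
\]
This gives every assertion except the bound on the $-$ component of $d_+$. For that bound we may set $S=0$ and $E_+=0$, at the cost of $O(|\sigma|(|S|+\sigma^2))$. By \eqref{N}, the component then equals $\int(s_+-\lambda_+)\p_{w_+}N_-\dd w_+$ over an interval of length $|\sigma|$. This is $O(|\sigma|^3)$, because $s_+$ is the average of $\lambda_+$ over the interval up to $O(\sigma^2)$.
\end{proof}

\subsection{The linear and conical solutions}
The linearized equations are $(\p_t\pm\p_r)W_\pm=\pm W_\mp/(2r)$. Let $m=bb'/\beta$. The von K\'arm\'an--Moore solution of these equations, and its radiation field, are
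\[
(P^\lin,\Theta^\lin)=\int_{\xi<t-r}\Big(1,\frac{t-\xi}r\Big)\frac{\mathrm dm(\xi)}{\sqrt{(t-\xi)^2-r^2}},\qquad f(y)=\sqrt2\int_{\xi<y}\frac{\mathrm dm(\xi)}{\sqrt{y-\xi}}=\sqrt{2\beta}\,F(\beta y).
\]
We write $w^\lin_\pm=P^\lin\pm\Theta^\lin$ and $W^\lin=r^{1/2}w^\lin$. Let $w^*=(m/r,-m/r)$ be the incompressible source flow. Below, $\Gamma$ denotes either the part of a line $r=\mathrm{const}$ in $\Omega_T$, or the wall $\Gamma_b$ of $\Omega_T$, on which $r\asymp\delta$. We put $\|g\|_\Gamma=\int_\Gamma|g|\dd t$, and write $\|g(r)\|$ for this norm on a line. The next two lemmas are proved in the appendix.

\begin{lemma}\label{lemKM}
We have $\|w^\lin-w^*\|_\Gamma\lessapprox\delta^2(1+r)^{-1/2}$, $\|\Theta^\lin-m/b\|_{\Gamma_b}\lesssim\delta^2$ and $\|f\|_{L^1}\lesssim\delta^2$. For $r\ge1$,
\[
\|W_-^\lin(r)\|+\|W^\lin_+(r)-f(\cdot-r)\|\lesssim\delta^2r^{-1/2}.
\]
\end{lemma}

\begin{lemma}\label{lemTM}
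There is an entropy solution $U^c(r/t)$ past the cone $r=\delta t$, with one shock at $r/t=\xi_0=1+O(\delta^2)$, of strength $O(\delta^2)$. Behind the shock $S$ is constant, and
\[
|U^c(\xi)|\lesssim\frac{\delta^2}\xi,\qquad\int_\delta^{\xi_0}\xi^{1/2}|(U^c)'|\dd\xi\lesssim\delta^{3/2},\qquad\int_\delta^\infty\xi^{1/2}|w^c(\xi)-w^\lin(1,\xi)|\dd\xi\lessapprox\delta^3.
\]
\end{lemma}

We use $U^c$ for $0<t\le1$. It remains to solve
\[
(\mathbf{IBVP})\qquad\text{\eqref{euler}--\eqref{entropy} in }\Omega_\infty,\qquad U(1,\cdot)=U^c,\qquad\vartheta=\vartheta_b\ \text{ on }\Gamma_b .
\]

\section{Linearized Problem}

Put $r_*=L+1$. We consider
\begin{equation}\label{lin}
(\p_t+\p_r)Z_+=\frac{Z_-}{2r}+\nu_++\p_t\psi,\qquad(\p_t-\p_r)Z_-=-\frac{Z_+}{2r}+\nu_-,
\end{equation}
where $\nu_\pm$ are finite measures. We shall often use the \emph{transport inequality}: if $g\in BV$ and $(\p_t\pm\p_r)g=\nu$, then $(\p_t\pm\p_r)|g|\le|\nu|$. Thus the outflow of $|g|$ from a region is at most its inflow plus the mass of $|\nu|$.

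\begin{proposition}\label{proplin}
Let $T<\infty$, and let $Z,\psi\in BV(\Omega_T)$ have bounded support and satisfy \eqref{lin}. Suppose that $\psi$ vanishes for $r<r_*$ and near $t=1$. Put
\[
D=\|Z_+-Z_-\|_{\Gamma_b}+\int(1+r)^{\frac15}|Z(1,r)|\dd r+\int_{\Omega_T}(1+r)^{\frac15}\Big(\mathrm d|\nu_+|+\mathrm d|\nu_-|+\frac{|\psi|}r\dd t\dd r\Big).
\]
Then, uniformly in $T$, we have $\|Z\|_\Gamma\lessapprox D$ on the wall and for $r\le r_*$, and $\|Z_-(r)\|\lessapprox r^{-1/5}D$ for $r\ge r_*$.
\end{proposition}

\begin{proof}
\emph{Step 1. Kernels.} Let $K_0,K_1$ be the modified Bessel functions, and let $\operatorname{Re}s\ge0$, $s\ne0$. The function $r\operatorname{Re}\big(K_0(sr)\overline{K_1(sr)}\big)$ is positive for large $r$, and its derivative is $-r\operatorname{Re}s\,(|K_0|^2+|K_1|^2)$. Hence it is always positive, and $K_1$ and $K_0+K_1$ have no zeros in the closed right half-plane. Set $k_\pm(z)=(z/2\pi)^{1/2}e^z(K_0\pm K_1)(z)$. The classical expansions, which may be differentiated, give
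\[
k_\pm=\pm(2\pi z)^{-\frac12}\big(1+O(|z|^{\frac12})\big)\ \ (z\to0),\qquad k_+=1+O(|z|^{-1}),\quad k_-=-\frac1{4z}+O(|z|^{-2})\ \ (z\to\infty).
\]
For $0<\varrho\le r$ put $H_\pm(r,\varrho)=k_\pm(sr)/k_+(s\varrho)$. Write $\|\cdot\|_*$ for the total mass of the measure on $[0,\infty)$ with a given Laplace transform. We claim that
\begin{equation}\label{kern}
\|H_+\|_*+\|(K_0/K_1)(sr)\|_*\lesssim1,\qquad\|H_-\|_*\lesssim(\varrho/r)^{1/2},\qquad\|sH_-\|_*\lesssim1/r.
\end{equation}
Let $s=i\zeta$, and let $\chi\in C_c^\infty(\R)$ equal $1$ near $0$. Consider the three functions
\[
H_+-(\varrho/r)^{\frac12}\chi(r\zeta)-\big(1-\chi(\varrho\zeta)\big),\qquad rsH_-+\tfrac14\big(1-\chi(\varrho\zeta)\big),\qquad H_-+(\varrho/r)^{\frac12}\chi(r\zeta).
\]
Together with their $\zeta\p_\zeta$-derivatives, the first two are $O(\min\{|\varrho\zeta|^{1/2},|\varrho\zeta|^{-1}\})$, and the third is $O((\varrho/r)^{1/2}\min\{|r\zeta|^{1/2},|r\zeta|^{-1/2}\})$. If $g$ is supported in a dyadic interval, then Plancherel's theorem gives $\|\check g\|_{L^1}\lesssim\sup(|g|+|\zeta g'|)$. Summing over dyadic pieces bounds the masses as claimed. The quotient $K_0/K_1$ is treated in the same way. The measures are supported in $[0,\infty)$, because the symbols are bounded and analytic in $\operatorname{Re}s>0$. This proves \eqref{kern}.

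\emph{Step 2. A straight wall.} Suppose that $Z$ has bounded support and solves \eqref{lin} on $\R\times(r_0,\infty)$, where $r_0\asymp\delta$. Let $h=(Z_+-Z_-)(\cdot,r_0)$, and take the Laplace transform in $t$. The homogeneous system in $r$ has zero trace and the solution $e^{-sr}(k_+,k_-)(sr)$. Integrate the Wronskian of this solution with $\hat Z$ from infinity. For $\hat X=\hat Z_--(k_-/k_+)(sr)\hat Z_+$ and $\hat n=\hat\nu_++s\hat\psi$, this gives
\[
\hat X(r)=\int_r^\infty e^{-s(\varrho-r)}\big(H_+(\varrho,r)\hat\nu_-+H_-(\varrho,r)\hat n\big)\dd\varrho .
\]
The boundary condition and the first equation of \eqref{lin} then give
\begin{gather*}
\hat Z_+(r_0)=\tfrac12\big(1+(K_0/K_1)(sr_0)\big)\big(\hat h+\hat X(r_0)\big),\\
\begin{pmatrix}\hat Z_+\\\hat Z_--\hat X\end{pmatrix}(r)=e^{-s(r-r_0)}\begin{pmatrix}H_+\\H_-\end{pmatrix}(r,r_0)\hat Z_+(r_0)+\int_{r_0}^re^{-s(r-\varrho)}\begin{pmatrix}H_+\\H_-\end{pmatrix}(r,\varrho)\Big(\frac{\hat X}{2\varrho}+\hat n\Big)\dd\varrho .
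\end{gather*}
By \eqref{kern}, $\|X(r)\|\lesssim(1+r)^{-1/5}D$, and then
\begin{equation}\label{straight}
\|Z(r)\|\lesssim\big(1+\log(r/r_0)\big)D\quad(r_0\le r\le r_*),\qquad\|Z_-(r)\|\lesssim(1+r)^{-1/5}D\quad(r\ge r_0).
\end{equation}
The formulas also show that a source acts only in its forward characteristic cone.

\emph{Step 3. The curved wall.} Let $y=t-r$, $z=t+r$, and let $\mathsf b(z)$ be the radius of the wall point with coordinate $z$. Fix a small $\eta_0>0$. Choose $1+b(1)=z_0<\dots<z_J=L+b(L)$, with $J$ independent of $\delta$, such that $|\mathsf b-r_j|\le\eta_0\delta$ on $[z_j,z_{j+1}]$, where $r_j=\mathsf b(z_j)$. Put $z_{J+1}=\infty$ and $\mathcal D_j=\Omega_T\cap\{z_j<z<z_{j+1}\}$.

In $\mathcal D_j$ we keep $y$ and replace $z$ by $\tilde z=z-2(\mathsf b(z)-r_j)$. Then $\mathrm d\tilde z/\mathrm dz=1+O(\delta)$. The new radius $\tilde r=(\tilde z-y)/2$ equals $r_j$ on the wall, and $|\tilde r-r|\le\eta_0\delta$. The form \eqref{lin} is preserved, with additional sources bounded by $C(\eta_0\delta\tilde r^{-2}+\delta\tilde r^{-1})|Z|$. For $j=J$ the change of variables is the identity. For $j<J$ we have $\tilde r\le r_*$ in $\mathcal D_j$.

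Apply Step 2 to $Z\mathbf 1_{\mathcal D_j}$. The sources created by the cutoff on $\{t=T\}$ and $\{z=z_{j+1}\}$ do not act in $\mathcal D_j$. The source on $\{t=1\}$ is bounded by $CD$. The source on $\{z=z_j\}$ is the trace of $Z_+$. By the transport inequality it is at most $C(D+A_j)$, where
\[
A_j=\int_{\Omega_T\cap\{z<z_j\}}\frac{|Z|}r\dd t\dd r+\|Z\|_{\Gamma_b\cap\{z<z_j\}}.
\]
By \eqref{straight}, the additional sources have mass at most $C(\eta_0+\delta|\log\delta|^2)$ times the total data, themselves included. They are absorbed if $\eta_0$ is small. We obtain $A_{j+1}\lessapprox D+A_j$ for $j<J$, and so $A_J\lessapprox D$.

Step 2 in $\mathcal D_J$ now gives the assertions on the wall and for $r\ge r_*$. It also gives $\int_{\Omega_T\cap\{r<r_*\}}|Z|/r\lessapprox D$. The assertion for lines with $r\le r_*$ follows from the transport inequalities, applied to $Z_+$ outward from the wall and to $Z_-$ inward from $r_*$.
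\end{proof}

\section{Approximate Solutions}

We use the weights $\omega_+\le\omega_-\le\omega_0$ and the amplitudes $q_2\le q$ defined by
\[
\omega_+=r^{\frac12},\qquad\omega_-=r^{\frac12}(1+r)^{\frac34},\qquad\omega_0=(1+r)^{\frac54},\qquad q_2=|w|^2+\frac{\eps|w|}{\omega_0},\qquad q=|P|+q_2.
\]
Let $\tau$ be the step size, and consider times $t\le T$. Constants in $\cO(\cdot)$ may depend on $\delta$ and $T$, but not on $\tau$. We always take $\tau$ small in terms of $\delta$ and $T$.

\subsection{The scheme}
Let $t_0=1$, $t_{n+1}=t_n+\tau$ and $b_n=b(t_n)$. The profile $U^n(r)$, $r\ge b_n$, has bounded support and finitely many ordered fronts at points $r_k\ge b_n$, some of which may coincide. Between fronts it solves $U_r=N/r$. Front $k$ belongs to a family $i$. It has lower state $U_k$, jump $J_k=J_i(\sigma_k;U_k)$, speed $s_k=s_i(\sigma_k;U_k)$ and \emph{weighted strength} $\hs_k=\omega_i(r_k)\sigma_k$. Rarefaction fronts have $|\sigma_k|\le\tau$. The wall state $U_b^n$, which lies below any fronts located at $b_n$, satisfies $\vartheta=\vartheta_b(t_n)$. We extend $U^n$ by the constant $U^n_b$ to $r<b_n$. We obtain $U^{n+1}$ in three stages.

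\smallskip
\emph{Transport.} For $t_n\le t\le t_{n+1}$, the continuous part of $U^n$ and the vectors $J_k$ are frozen, and the fronts move. Fronts of different families cross when they meet. Fronts of the same family join when they meet, and form a \emph{cluster} $\cC$ with $J_\cC=\sum_{k\in\cC}J_k$ and $\sigma_\cC=\sum_{k\in\cC}\sigma_k$. A single front is also called a cluster. Each cluster moves with speed $s_i(\sigma_\cC;U_\cC)$, where $U_\cC$ is the current state just below it.

If several clusters are at one point, we cross or join one adjacent pair whose lower member is not the slower, and repeat until the speeds increase. Each such operation reduces the number of clusters or the number of pairs of families in the wrong order. Hence there are finitely many of them. We shorten the step, by a factor of at most two, so that no collision occurs at $t_{n+1}$; this is not recorded in the notation. Let $r_k'$ be the final position of front $k$, and $\chi_k=\mathbf 1_{\{r>r_k\}}-\mathbf 1_{\{r>r_k'\}}$. The result is $\tilde U=U^n-\sum_kJ_k\chi_k$.

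\smallskip
\emph{Source.} Remove the clusters with $r_k'\le b_{n+1}$, and set, for $r>b_{n+1}$,
\begin{equation}\label{V}
V=\tilde U+\frac\tau rM(\tilde U)-\sum_k\frac{[N]_k}{r_k}(r-r_k)\chi_k .
\end{equation}
Here $[\,\cdot\,]_k$ is the jump across front $k$ of $U^n$. The last term restores the slope $N/r$ on the interval swept by the front, and adds $[N]_k(r_k'-r_k)/r_k$ to its jump.

\smallskip
\emph{Projection.} Take a fine partition containing the jump points of $V$. On each cell, replace $V$ by the solution of $U_r=N/r$ with the same value at the lower end. Resolve every jump by the Riemann solver. Restore the wall condition by a $+$-wave at $b_{n+1}$. Finally, split the rarefactions into fronts of size at most $\tau$.

As the mesh tends to zero, the cellwise solution converges uniformly to $V$. The jumps at the added partition points tend to zero uniformly and have no $S$-component. Their sum, with the weight $\omega_-$, is asymptotically at most $\int\omega_-|V_r-N(V)/r|\dd r$, where $V_r$ is the pointwise derivative. Hence the contacts that they generate have vanishing total strength. We fix the mesh so that all these discretization errors are at most $\tau^2$.

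\smallskip
The profile $U^0$ is the projection of $U^c$. Put $L_n=\sum_k|\hs_k|$. Lemma \ref{lemTM} gives $L_0\lesssim\delta^{3/2}$.

\subsection{Estimates for one step}
In this subsection we assume that
\begin{equation}\label{hyp}
L_n\le C_0\eps,\qquad|w^n|\le C_1\eps r^{-1/2},\qquad|S^n|\le C_1\eps/\omega_0,
\end{equation}
where $C_0,C_1$ will be fixed independently of $\delta$. The same bounds, with larger constants, then hold during the step. Since $\eps\ll\delta\lesssim r$, every acoustic cluster satisfies
\begin{equation}\label{small}
|S|+\sigma_\cC^2\lesssim\eps/(1+r).
\end{equation}
Also $|w||U|\lesssim q_2$, so that $|M|+|\Xi|\lesssim q$.

Two fronts are \emph{approaching} if the lower one belongs to a faster family, or if they belong to the same family and are not both rarefactions. In particular, two contacts are approaching. Let $Q_n=\sum|\hs_k\hs_l|$, summed over approaching pairs. Let $I_n$ be the part of this sum due to pairs that cross or join during the step, and put $\iota_n=\tau+I_n$.

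\begin{lemma}\label{lemtr}
Let $X_k$ be the total strength of the fronts that cross front $k$. At any time of the transport stage, an acoustic cluster at radius $r$ satisfies
\begin{equation}\label{defect}
|J_\cC-J_i(\sigma_\cC;U_\cC)|\lesssim\sum_{k\in\cC}|\sigma_k|\Big(X_k+\frac{\tau\eps}{r(1+r)}\Big)+\frac\eps{r^{1/2}}\sum_{\substack{k,l\in\cC\\\rm approaching}}|\sigma_k\sigma_l| .
\end{equation}
For every smooth function $g$ of the state, the final clusters satisfy $\sum_\cC\big|[g]_\cC-\sum_{k\in\cC}[g]_k\big|=\cO(\iota_n)$, and
\begin{equation}\label{expand}
\sum_k|\sigma_k||r_k'-r_k-\tau s_k|+\Big\|g(\tilde U)-g(U^n)+\sum_k[g]_k\chi_k\Big\|_{L^1}=\cO(\tau\iota_n).
\end{equation}
\end{lemma}

\begin{proof}
Number the members of $\cC$ upward. Define $U'_1=U_\cC$ and $U'_{k+1}=U'_k+J_i(\sigma_k;U_k')$. By \eqref{same} and induction, $\sum_kJ_i(\sigma_k;U'_k)$ differs from $J_i(\sigma_\cC;U_\cC)$ by at most the last term of \eqref{defect}. On the other hand, $U_k-U_\cC-\sum_{j<k}J_j$ consists of the jumps that have crossed $k$ and of a change $O(\tau/r)$ in $w$. Let $\Delta=\sum_k|J_k-J_i(\sigma_k;U_k')|$. By \eqref{E} and \eqref{small},
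\[
\Delta\lesssim\sum_{k\in\cC}|\sigma_k|\Big(X_k+\frac{\tau\eps}{r(1+r)}+\Delta\Big).
\]
Since $\sum|\sigma_k|\lesssim\eps\delta^{-1/2}$ is small, \eqref{defect} follows. Its right side is $\cO(\iota_n)$.

Suppose that two rarefaction clusters of strengths $\sigma,\sigma'$ are adjacent at one point. By genuine nonlinearity and \eqref{defect}, the upper speed exceeds the lower one by at least $C^{-1}(|\sigma|+|\sigma'|)-\cO(\iota_n)$. They can therefore join only if $|\sigma|+|\sigma'|=\cO(\iota_n)$. Joining a shock cannot enlarge a rarefaction. Hence all rarefaction clusters have size $\cO(\iota_n)$.

Let $\Sigma_s$ and $\Sigma_r$ be the total strengths of the shock and rarefaction fronts in a cluster. We have just shown that $\Sigma_r\le\Sigma_s+\cO(\iota_n)$, so $\Sigma_r^2\le\Sigma_r\Sigma_s+\Sigma_r\cO(\iota_n)$. Thus, if $X_k'$ is the total strength of all other fronts that cross or join $k$, then $\sum_k|\sigma_k|(X_k'+\tau)=\cO(\iota_n)$.

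At all times, front $k$ moves with speed $s_k+\cO(X_k'+\tau)$, and $[g]_\cC=\sum_{k\in\cC}\big([g]_k+|\sigma_k|\cO(X_k'+\tau)\big)$. As a measure in $r$, $g(\tilde U)-g(U^n)$ is the time integral of the point masses $-[g]_\cC\dot r_\cC$ at $r_\cC(t)$. The remaining assertions follow.
\end{proof}

For $\eta\in(0,1)$, let $\ell_n=\ell_n(\eta)$ be the total strength of the acoustic fronts in $[b_n,b_n+\eta\delta]$. Let $R_n$ be the sum of $|\hs_k|$ over the removed $-$-fronts. No $+$-front is removed, since these are faster than the wall.

\begin{lemma}\label{lemstep}
Before its rarefactions are split, $U^{n+1}$ has one front for each retained cluster $\cC$, and some new fronts. The front corresponding to $\cC$ has weighted strength $\sum_{k\in\cC}c_k\hs_k$ plus an error. Here $0\le c_k\le1$, and $c_k=1$ for the families $+$ and $0$. Call the sum of the absolute values of these errors and of the new weighted strengths the \emph{production}. Apart from a contribution at most $C_2R_n$ to the $+$-wave at the wall, where $C_2$ is independent of $C_0,C_1$, the production is at most
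\begin{equation}\label{Pi}
\begin{split}
\Pi_n=C\Big\{&\frac{I_n}\delta+\tau\eps\sum_{k\ \rm acoustic}|\hs_k|\frac{(1+r_k)^{3/4}}{r_k^2}+\tau\eps\sup_{r\ge b_n}\frac{|w^n|}{\sqrt{r+r^2}}+\tau\int_{b_n}^\infty\frac{\omega_-q(U^n)}{r^2}\dd r\\
&+\delta^{\frac12}|\vartheta_b(t_{n+1})-\vartheta_b(t_n)|+\delta^{-\frac12}\Big(\tau q(U_b^n)+\tau\ell_n+\int_{t_n}^{t_{n+1}}b'^2\dd t\Big)\Big\}+\cO(\tau\iota_n).
\end{split}
\end{equation}
For $\varrho\ge1$, the production in the family $+$ within $r\ge\varrho$ is at most $C(\varrho^{-3/4}\Pi_n+\tau\varrho^{-3/2})+\cO(\tau\iota_n)$.
\end{lemma}

\begin{proof}
We omit errors whose sum is $\cO(\tau\iota_n)$. By \eqref{V} and Lemma \ref{lemtr}, the jump of $V$ at a cluster is then $J_\cC+\tau\sum_{k\in\cC}d_i(\sigma_k;U_k)/r_k$, and we may take $r_k'=r_k+\tau s_k$.

\emph{Step 1. Acoustic clusters.} For $i=\pm$, by \eqref{drift}, the $i$-th component of this jump is
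\[
\sigma'=\sum_{k\in\cC}\sigma_k\Big(1\mp\frac\tau{2r_k}+O(\tau\eps r_k^{-3/2})\Big),\qquad\text{while}\qquad\Big(\frac{r_k'}{r_k}\Big)^{1/2}=1\pm\frac\tau{2r_k}+O(\tau\eps r_k^{-3/2}).
\]
Hence
\begin{equation}\label{diag}
\omega_i(r_\cC)\sigma'=\sum_{k\in\cC}c_k\hs_k\big(1+O(\tau\eps r_k^{-3/2})\big),
\end{equation}
where $c_k=((1+r_k')/(1+r_k))^{3/4}\le1$ if $i=-$.

The state $V(r_\cC-)$ differs from $U_\cC$ by $O(\tau/r)$, and only in $w$. By \eqref{E}, \eqref{drift} and \eqref{small}, the jump of $V$ therefore differs from $J_i(\sigma';V(r_\cC-))$ by at most the right side of \eqref{defect}, plus $C\tau\eps\sum|\sigma_k|r_k^{-3/2}$ if $i=-$. This quantity bounds the new waves and the correction to $\sigma'$. We multiply it by the largest weight $\omega_0$, and use
\[
\frac{\omega_0}{\omega_i\omega_j}\lesssim\frac1\delta\ \ (i\ne j),\qquad\frac{\eps\,\omega_0}{r^{1/2}\omega_+^2}\lesssim\frac1\delta,\qquad\frac{\omega_0}{\omega_+r(1+r)}+\frac{\omega_0}{\omega_-r^{3/2}}\lesssim\frac{(1+r)^{3/4}}{r^2}.
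\]
Together with \eqref{diag}, this gives the first two terms of \eqref{Pi}.

\emph{Step 2. Contacts.} The added jump is $O(\tau\sum|\sigma_k||w^n(r_k)|/r_k)$ and has no $S$-component. It generates acoustic waves of this size, and changes the contact strength only by their cubes. Moreover, $s_k=O(|w^n(r_k)|)$, so $\omega_0$ changes by a factor $1+O(\tau|w^n|/(1+r))$. Since $\omega_-/(r\omega_0)=(r+r^2)^{-1/2}$, we get the third term.

\emph{Step 3. The continuous part.} Between clusters, $\tilde U_r=\mathbf 1_{\{r>b_n\}}N(U^n)/r$. Differentiate \eqref{V} and use \eqref{expand} with $g=N$. In $L^1(b_{n+1},\infty)$ we obtain
\[
V_r-\frac{N(V)}r=\frac{\tau\,\Xi(U^n)}{r^2}-\mathbf 1_{\{r<b_n\}}\frac{N(U_b^n)}r+\cO(\tau\iota_n).
\]
The first term on the right gives the fourth term of \eqref{Pi}. The second contributes $C\delta^{-1/2}|b_{n+1}-b_n||w_b^n|$, and $|b_{n+1}-b_n||w^n_b|\le\int b'^2\dd t+\tau q(U_b^n)$.

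\emph{Step 4. The wall.} Removed contacts do not change $w$. By \eqref{V}, the $w$-components of $V(b_{n+1}+)$ and $U_b^n$ differ by the jumps of the removed $-$-fronts, and by
\[
\delta^{-1}O\big(|b_{n+1}-b_n||w_b^n|+\tau q(U_b^n)+\tau\ell_n\big).
\]
The wave that restores the wall condition is bounded by these quantities and the change of $\vartheta_b$. Its weight is comparable to $\delta^{1/2}$. This proves \eqref{Pi}.

For the last assertion, note that away from the wall all errors except that in \eqref{diag} were estimated with a weight at least $\omega_-=(1+r)^{3/4}\omega_+$.
\end{proof}

\subsection{Global estimates and convergence}
Put $Y_n=L_0+\sum_{j<n}\Pi_j$. We continue the scheme as long as $Y_n\le\eps$.

\begin{proposition}\label{propY}
One can fix $C_0,C_1$ and $\eta$, independently of $\delta$ and $T$, with the following property. If $Y_n\le\eps$, then \eqref{hyp} holds, $\sum_{j\le n}I_j\lesssim\eps^2$, and
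\begin{equation}\label{flux}
\sum_{j\le n}\ \sum_{k\ \rm acoustic}|\hs_k|\int\phi|\chi_k|\dd r\lesssim\eps\int\phi\dd r\qquad\text{for all }\phi\ge0,
\end{equation}
where the inner sum refers to step $j$. Moreover,
\begin{equation}\label{Y}
Y_{n+1}\le\frac\eps2+C\mathcal K_n,\qquad\mathcal K_n=\sum_{j\le n}\tau\int_{b_j}^\infty\frac{\omega_-q(U^j)}{r^2}\dd r .
\end{equation}
\end{proposition}

\begin{proof}
We argue by induction on $n$. Lemma \ref{lemstep}, applied to the family $-$, gives $\sum_{j<n}R_j\le Y_n$. Hence $L_n\le(1+C_2)\eps$, which fixes $C_0$.

Summing the jumps of $S$ from infinity gives $|S^n|\lesssim\eps/\omega_0+\eps^3r^{-3/2}\lesssim\eps/\omega_0$. Let $\mathsf w=\sup r^{1/2}|w^n|$. Integrate \eqref{block} from infinity for $r^{1/2}P$, and from the wall for $r\Theta$, using $\Theta=\vartheta_b+O(|w|^2)$ there. This gives $\mathsf w\le C(\eps+\mathsf w^2\delta^{-1/2})$, with $C$ independent of $C_1$. The previous step, or Lemma \ref{lemTM} if $n=0$, gives $\mathsf w\le C'(C_1)\eps$. Hence $\mathsf w\le2C\eps$ for small $\delta$. This fixes $C_1$ and proves \eqref{hyp}.

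The potential $Q$ does not increase under multiplication by $c_k$, removal of fronts or splitting of rarefactions. When a cluster is replaced by its signed sum, its internal pairs disappear, and its pairing with other fronts does not increase. Finally, $Q$ is Lipschitz in the weighted strengths with constant $C\eps$. Thus $Q_{j+1}\le Q_j-I_j+C\eps(R_j+\Pi_j)$ for $j<n$. Since $I_n\le Q_n$, we get $\sum_{j\le n}I_j\lesssim\eps^2$. In particular,
\begin{equation}\label{negl}
\sum_{j\le n}\tau\iota_j=\cO(\tau).
\end{equation}

For the family $+$, consider $\sum|\hs_k|\int_{r_k}^\infty\phi$. It decreases by $\sum|\hs_k|\int\phi|\chi_k|$ in each transport stage, and its total increase is at most $C\eps\int\phi$. For the family $-$, use $\sum|\hs_k|\int_0^{r_k}\phi$. This proves \eqref{flux}. The same argument in the variable $r-b(t)$ gives, for each fixed $\eta$,
\begin{equation}\label{layer}
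\sum_{j\le n}\tau\,\ell_j(\eta)\lesssim\eta\,\delta^{1/2}\eps .
\end{equation}

We now sum \eqref{Pi}. Acoustic fronts have speeds close to $\pm1$, so by \eqref{flux} the first two terms contribute $C\eps^2/\delta$. For the third, we use
\[
\sup\frac{|w^j|}{\sqrt{r+r^2}}\lesssim\sum_{k\ \rm acoustic}\frac{|\sigma_k|}{\sqrt{r_k+r_k^2}}+\int\frac{|w^j|\dd r}{r\sqrt{r+r^2}} .
\]
By \eqref{flux} and the definition of $q_2$, it contributes $C(\eps^2|\log\delta|+\mathcal K_n)$. Integrating $U_r=N/r$ and \eqref{block} across the wall layer gives
\[
q(U_b^j)\lesssim\ell_j+\frac1{\eta\delta}\int_{b_j}^{b_j+\eta\delta}q(U^j)\dd r .
\]
With \eqref{negl} and \eqref{layer}, we arrive at
\[
Y_{n+1}\le C\big(\delta^{3/2}+\eps^2/\delta+\eta\eps+\mathcal K_n/\eta\big)+\cO(\tau),
\]
where $C$ does not depend on $\eta$. Fix $\eta$ small and use \eqref{eps} to get \eqref{Y}.
\end{proof}

\begin{proposition}\label{proplim}
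Suppose that, for a sequence $\tau\to0$, the scheme runs up to times converging to $T>1$. Then a subsequence converges, in $L^1(\mathrm dr)$ at each time, to a solution $U\in BV(\Omega_T)$ of $(\mathbf{IBVP})$ on $\Omega_T$ such that
\begin{equation}\label{sup}
|w|\lesssim\eps r^{-1/2},\qquad|S|\lesssim\eps/\omega_0,\qquad U=0\ \text{ for }r>3t/2.
\end{equation}
For every $T'\le T$ and every continuous $\phi(r)\ge0$,
\begin{equation}\label{TVt}
\int_{\Omega_{T'}}\phi\,|\p_tw_\pm|\lesssim\eps\int\frac\phi{\omega_\pm}\dd r+\int_{\Omega_{T'}}\frac{\phi\,q}r\dd t\dd r .
\end{equation}
\end{proposition}

\begin{proof}
By \eqref{V} and \eqref{expand}, every smooth $g$ satisfies
\begin{equation}\label{incr}
g(U^{n+1})-g(U^n)=-\sum_k[g]_k\chi_k+\frac\tau r(\nabla g\cdot M)(U^n)+\cO(\tau\iota_n)
\end{equation}
in $L^1(r>\max\{b_n,b_{n+1}\})$. The profiles have variation $\cO(1)$ and change by $\cO(\tau)$ in $L^1$ in each step. Helly's theorem gives a limit satisfying the initial condition and \eqref{sup}.

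Let $g$ be one of $\rho u$, $\rho u^2+p$, $\rho uv$, $\rho uS$, and let $h$ be its flux, so that $\nabla h=\nabla g\,A$. Between fronts, $\nabla g\cdot M/r=\nabla g\cdot G/r-h_r$. Test \eqref{incr} with $\varphi\in C_c^\infty(\Omega_T)$ and use \eqref{expand}. The right side becomes
\[
\tau\int\Big(h\varphi_r+\frac{\nabla g\cdot G}r\varphi\Big)\dd r+\tau\sum_k\varphi(t_n,r_k)\big([h]_k-s_k[g]_k\big)+\cO(\tau\iota_n).
\]
The last bracket is $O(\tau|\sigma_k|)$ at rarefaction fronts. At other fronts it vanishes, except for $g=\rho uS$, when it is nonnegative. Summing over $n$ and using \eqref{negl}, we obtain \eqref{euler}--\eqref{entropy}.

By \eqref{layer}, $\sum_n\tau|\vartheta(U^n(b_n+\eta\delta))-\vartheta_b(t_n)|=\cO(\eta)$ for every $\eta$. This gives the wall condition. Finally, take $g=w_\pm$ in \eqref{incr}. Contacts do not contribute, and by \eqref{E} and \eqref{small} a $+$-front has $|[w_-]_k|\lesssim\eps|\sigma_k|/(1+r_k)$. Hence \eqref{flux} and lower semicontinuity give \eqref{TVt}.
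\end{proof}

\section{Solutions to Problem $(\mathbf{IBVP})$}

\subsection{\emph{A priori} estimates}
Put $\Phi(W,r)=W-\frac\kappa2r^{-1/2}W^2$ and $Z=W-W^\lin$.

\begin{proposition}\label{propap}
Let $U$ be as in Proposition \ref{proplim}. The following statements hold uniformly in $T$.

{\rm(i)} $\|q\|_\Gamma\lessapprox\delta^2(1+r)^{-1/2}$.

{\rm(ii)} There are measures $\nu_\pm$ and $\nu\ge|\nu_\pm|$, with $\int(1+r)^{1/5}\dd\nu\lesssim\delta^{5/2}$, such that
\begin{equation}\label{Weq}
\p_rW_++\p_t\Phi(W_+,r)=\frac{W_-}{2r}+\nu_+,\qquad(\p_t-\p_r)W_-=-\frac{W_+}{2r}+\nu_- .
\end{equation}
Moreover, for every constant $l$,
\begin{equation}\label{kruz}
\p_r|W_+-l|+\p_t\big\{\operatorname{sgn}(W_+-l)\big(\Phi(W_+,r)-\Phi(l,r)\big)\big\}\le\bar\nu:=\nu+\frac{|W_-|}{2r}.
\end{equation}

{\rm(iii)} For $r\ge r_*$, we have $\|q_2(r)\|\lesssim\delta^3/r$, $\|Z_-(r)\|\lessapprox\delta^{5/2}r^{-1/5}$ and $\|Z_+(r)\|\lesssim\delta^{2+\alpha}+\eps^2r^{1/2}$.
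\end{proposition}

\begin{proof}
We first assume that, for all $\Gamma$,
\begin{equation}\label{boot}
\|w-w^*\|_\Gamma\le\delta^{1/2}\eps(1+r)^{-1/2},
\end{equation}
and we show that $\delta^{1/2}\eps$ can be replaced by the much smaller number $C\delta^2|\log\delta|^C$. The best constant in \eqref{boot} on $\Omega_{T'}$ is continuous in $T'$ and vanishes at $T'=1$. So this will prove \eqref{boot} and all its consequences.

\emph{Step 1. Consequences of \eqref{boot}.} We have $|w|^2\le2|w^*|^2+2|w-w^*|^2$ and $|w^*|+\|w^*\|_\Gamma\lesssim\delta^2/r$. By \eqref{sup} and \eqref{eps},
\begin{equation}\label{q2}
\|q_2\|_\Gamma\lesssim\frac{\delta^4}{r^2}+\frac{\delta^{1/2}\eps^2}r\lesssim\frac{\delta^3}r.
\end{equation}
Since $w_+^*+w_-^*=0$, the bound \eqref{boot} also holds for $P$, and so $\|q(r)\|/r\lesssim\eps/\omega_-$. By \eqref{TVt}, the $r$-marginal of $|\p_tw_\pm|$ is at most $C\eps\,\omega_\pm^{-1}\mathrm dr$. For $r\ge2$ the solution vanishes near $t=1$, so
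\begin{equation}\label{wminus}
|w_-|+|S|\lesssim\eps/\omega_- .
\end{equation}
For $r\le2$, this is contained in \eqref{sup}.

\emph{Step 2. Entropy production.} At almost every point of the jump set, $U$ satisfies the Rankine--Hugoniot and entropy conditions. The jump is thus a contact, across which $w$ is continuous, or a compressive acoustic shock of some strength $\sigma$. In particular, $w$ has a single trace on each line $r=\mathrm{const}$. Let $\mathfrak d$ be the measure $|\sigma|^3|\mathrm dr|$ on the shocks. The entropy production $\mathfrak p$, that is, the left side of \eqref{entropy}, satisfies $\mathfrak p\gtrsim r\mathfrak d$.

Let $\theta_\infty=p_\infty/((\gamma-1)\rho_\infty)$ and
\[
\mathcal E=-\rho u\big(u-u_\infty+\theta_\infty S/u_\infty\big)-(p-p_\infty).
\]
By Bernoulli's law, $\mathcal E$ vanishes to second order at $U=0$. On $S=0$, its quadratic part is $\frac12\rho_\infty(\beta^2(u-u_\infty)^2+v^2)$. Hence $-CS^2\le\mathcal E\le C|U|^2$. The first two equations of \eqref{euler} and the wall condition give
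\[
\Big[\int_b^\infty\mathcal E\,r\dd r\Big]_{t=1}^{t=T}+\frac{\theta_\infty}{u_\infty}\mathfrak p(\Omega_T)=\int_{\Gamma_b}(p-p_\infty)bb'\dd t .
\]
By \eqref{sup} we conclude that
\begin{equation}\label{diss}
\int_{\Omega_T}r\dd\mathfrak d\lesssim\eps^2+\delta^{3/2}\eps\lesssim\eps^2.
\end{equation}

\emph{Step 3. The equations for $W_\pm$.} By Vol'pert's chain rule \cite{Volpert}, the diffuse parts of the derivatives satisfy $w_r+(A^\flat)^{-1}w_t=(A^\flat)^{-1}(G_+,G_-)/r$. By \eqref{kappa} and \eqref{AG},
\[
(A^\flat)^{-1}=\operatorname{diag}\big(1-\kappa w_++O(|w_-|),\,-1+O(|w|)\big)+O(|S|).
\]
On a $+$-shock, $\mathrm dt/\mathrm dr=1-\kappa\bar w_++O(|w_-|+|S|+\sigma^2)$, where $\bar w_+$ is the mean of the two traces, and $[w_-]=O(|\sigma|(|S|+\sigma^2))$. Moreover, $W_+$ increases with $t$ across such a shock. The jump is therefore admissible for the concave flux $\Phi$, whose Rankine--Hugoniot slope is $1-\kappa\bar w_+$. On a $-$-shock, $\mathrm dt/\mathrm dr=-1+O(\eps r^{-1/2})$ and $[w_+]=O(\eps r^{-1/2}|\sigma|)$.

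Using \eqref{wminus}, we obtain \eqref{Weq} and \eqref{kruz} with
\[
\nu=C\Big(\frac{\eps r^{1/2}}{\omega_-}|\p_tw_+|+\eps|\p_tw_-|+r^{1/2}\mathbf 1_{\{r>1\}}\mathfrak d+r^{-1/2}q_2\Big).
\]
For $r\le1$, the cubic terms are covered by the first two terms, because $\sigma^2\lesssim\eps$. These two terms have $r$-marginal at most $C\eps^2\omega_-^{-1}\mathrm dr$. Hence \eqref{q2} and \eqref{diss} give $\int(1+r)^{1/5}\dd\nu\lesssim\eps^2+\delta^{5/2}$. This proves (ii).

\emph{Step 4. Comparison with the linear solution.} The function $Z$ satisfies \eqref{lin} with $\psi=\frac\kappa2r^{-1/2}W_+^2\mathbf 1_{\{r>r_*\}}$, once the rest of the quadratic flux is added to $\nu_+$. The $r$-marginal of $r^{-1/2}|\p_tW_+^2|$ is at most $C\eps^2r^{-1/2}\mathrm dr$, and $\|\psi(r)\|\lesssim\eps^2r^{-1/2}$. On the wall, $\Theta=m/b+O(|b'|^3+|w|^2)$. By Lemma \ref{lemKM} and \eqref{q2}, it follows that $\|Z_+-Z_-\|_{\Gamma_b}\lesssim\delta^{5/2}$. Lemma \ref{lemTM} controls $Z(1,\cdot)$. Hence $D\lesssim\delta^{5/2}$.

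If the body has corners, $W^\lin$ need not be in $BV$. We therefore apply Proposition \ref{proplin} with $W^\lin$ averaged over a short interval in $t$, and let the length of the interval tend to zero. All traces involved converge in $L^1$. The result is
\[
\|Z\|_\Gamma\lessapprox\delta^{5/2}\quad(r\le r_*),\qquad\|Z_-(r)\|\lessapprox\delta^{5/2}r^{-1/5}\quad(r\ge r_*).
\]
The transport inequality for $Z_+$, from $r_*$ to $r$, completes the proof of (iii). With Lemma \ref{lemKM}, we also obtain
\begin{equation}\label{tail}
\|W_-(\varrho)\|+\bar\nu(\{r\ge\varrho\})\lesssim\delta^2\varrho^{-1/2}+\delta^{2+\alpha}\varrho^{-1/5}\qquad(\varrho\ge r_*).
\end{equation}
Integrate \eqref{kruz} with $l=0$. The flux through $t=T$ is nonnegative, so $\|W_+(r)\|\le\|W_+(r_*)\|+\bar\nu(\{r\ge r_*\})\lesssim\delta^2$ for $r\ge r_*$. These bounds and Lemma \ref{lemKM} give $\|w-w^*\|_\Gamma\lessapprox\delta^2(1+r)^{-1/2}$ for all $\Gamma$. This improves \eqref{boot}, and together with \eqref{q2} it proves (i).
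\end{proof}

\subsection{Proof of Theorem \ref{thm1}}
Suppose that, for a sequence $\tau\to0$, the scheme stops at bounded times. That is, $Y_n\le\eps<Y_{n+1}$ for some $n=n(\tau)$ with $t_n$ bounded. We may assume that $t_n\to T\ge1$ and that the approximations converge as in Proposition \ref{proplim}. By Proposition \ref{propap}(i),
\[
\lim_{\tau\to0}\mathcal K_n=\int_{\Omega_T}\frac{\omega_-q}{r^2}\dd t\dd r\lessapprox\delta^2\int_{\inf b}^\infty r^{-3/2}(1+r)^{1/4}\dd r\lesssim\delta^{3/2},
\]
where the infimum is over $t\ge1$, and the limit is zero if $T=1$. By \eqref{Y} and \eqref{eps}, we get $Y_{n+1}<\eps$ for small $\tau$. This is a contradiction.

Thus the scheme reaches any given time when $\tau$ is small. A diagonal subsequence converges to a solution of $(\mathbf{IBVP})$ on $\Omega_\infty$. Joined to the conical flow, it solves Problem 1.1. The estimates follow from \eqref{sup} and Lemma \ref{lemTM}. \qed

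\section{Whitham's Approximation}

From now on $T=\infty$. Proposition \ref{propap} and \eqref{tail} remain valid, since they are uniform in $T$. In the variables $s=\sqrt r$ and $y=\beta(t-r)$, the equation
\begin{equation}\label{burgers}
\p_r\tilde W+\p_t\Phi(\tilde W,r)=0
\end{equation}
is the Burgers equation in \eqref{burgers0} for $\tilde W/\sqrt{2\beta}$, because $k_\infty=2\kappa\beta\sqrt{2\beta}$. Let $\tilde W$ be a bounded entropy solution of \eqref{burgers} for $r\ge\varrho\ge r_*$, integrable in $t$. The measure $\bar\nu$ in \eqref{kruz} does not depend on $l$. Hence Kruzhkov's doubling of variables \cite{Kru} gives
\begin{equation}\label{kato}
\p_r|W_+-\tilde W|+\p_t\Big\{\Big(1-\frac{\kappa(W_++\tilde W)}{2\sqrt r}\Big)|W_+-\tilde W|\Big\}\le\bar\nu .
\end{equation}
Therefore
\begin{equation}\label{stab}
\|(W_+-\tilde W)(r)\|\le\|(W_+-\tilde W)(\varrho)\|+\bar\nu(\{r\ge\varrho\})\qquad(r\ge\varrho).
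\end{equation}

\begin{proof}[Proof of Theorem \ref{thm2}]
Let $W^B(t,r)=\sqrt{2\beta}\,\mathcal F(\sqrt r,\beta(t-r))$. It solves \eqref{burgers} with datum $f$ at $r=0$. Replace the kernel $y^{-1/2}$ in the definition of $f$ by $\min\{y^{-1/2},\delta^{-1/2}\}$. This changes $f$ by $O(\delta^{5/2})$ in $L^1$, and gives a function whose supremum and variation are $O(\delta^{3/2})$. By the $L^1$-contraction property and the $L^1$-Lipschitz continuity of $BV$ solutions,
\[
\|W^B(\cdot,r)-f(\cdot-r)\|_{L^1(\R)}\lesssim\delta^{5/2}+\delta^3r^{1/2}.
\]
Combine this with Lemma \ref{lemKM} and Proposition \ref{propap}(iii). For $r_*\le r\le\delta^{-2\alpha}$ we get
\begin{equation}\label{WB}
\|(W_+-W^B)(\cdot,r)\|_{L^1(\R)}\lesssim\delta^2(\delta^\alpha+r^{-1/2}).
\end{equation}
By \eqref{stab} with $\varrho=\delta^{-2\alpha}$ and by \eqref{tail}, the same bound holds for all larger $r$. Finally, \eqref{PTheta} gives
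\begin{equation}\label{press}
\frac{\sqrt{2\beta r}}{\gamma M_\infty^2}\,\frac{p-p_\infty}{p_\infty}=\frac{W_+}{\sqrt{2\beta}}+O\big(|W_-|+r^{1/2}|w|^2\big).
\end{equation}
By \eqref{tail} and \eqref{q2}, the error term is $O(\delta^2r^{-1/2}+\delta^{2+\alpha}r^{-1/5})$ in $L^1(\mathrm dt)$. This proves \eqref{whitham}.
\end{proof}

\section{Proof of Theorem \ref{thm3}}

To pass from $L^1$ to the peak value, we need a one-sided estimate.

\begin{lemma}\label{lemol}
For all large $\varrho$, all $t\ge1$, and almost all $r'<r''$ in $[\varrho,2\varrho]$,
\[
W_+(t,r'')-W_+(t,r')\le C\varrho^{-1/2}(1+r''-r').
\]
\end{lemma}

\begin{proof}
Call the given time $t^*$. If $t^*<\varrho/2$, then $U=0$ on the interval. Otherwise let $t_*=t^*-\varrho/4$, and consider the approximate solutions in the region
\[
t_*\le t\le t^*,\qquad\varrho-2(t^*-t)\le r\le2\varrho .
\]
No $+$-cluster enters this region through its sides. Number the $+$-clusters in it upward, and let $r_j(t)$ be their positions. Let $\hs_j$ be the sum of the weighted strengths that the members of cluster $j$ had at the start of the current step. With $\kappa'=\kappa(2\varrho)^{-1/2}$, put
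\[
\mathcal G(t)=\max_{k\le l}\big(\kappa'(t-t_*)\Sigma_{kl}-(r_l-r_k)\big)_+,\qquad\Sigma_{kl}=\sum_{k\le j\le l}\hs_j .
\]
Then $\mathcal G(t_*)=0$, and $\mathcal G$ does not increase when clusters join or leave the region.

Suppose that $\mathcal G>0$, and let $(k,l)$ be a maximizing pair. Then $\Sigma_{kl}>0$ and $r_l-r_k\lesssim\varrho^{1/2}$. Also $\hs_k,\hs_l\ge0$, since otherwise an end cluster could be dropped. By the proof of Lemma \ref{lemtr}, both end clusters have strength $\cO(\iota_n)$. They therefore move with speed $\lambda_++\cO(\iota_n)$.

Between them, the continuous part of the profile varies by $O((r_l-r_k)\varrho^{-3/2})=O(\varrho^{-1})$. The fronts of the other families have total strength $O(\varrho^{-5/4})$. The $+$-fronts change $(w_-,S)$ by $O(\varrho^{-3/2})$, and they change $w_+$ by $r_k^{-1/2}\Sigma_{kl}+O(\varrho^{-1})+\cO(\tau)$. Since $|U|^2\lesssim\varrho^{-1}$ and $\p_{w_+}\lambda_+(0)=\kappa$, we get
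\[
\dot r_l-\dot r_k\ge\kappa'\Sigma_{kl}-C\varrho^{-1}-\cO(\iota_n).
\]
Thus $\mathcal G'\le C\varrho^{-1}+\cO(\iota_n)$ almost everywhere during transport.

At the end of a step, $\mathcal G$ increases by at most $C\varrho^{1/2}$ times the production in the family $+$ within $r\ge\varrho/2$. Splitting rarefactions does not increase it. By Lemma \ref{lemstep}, the total of this production over $[t_*,t^*]$ is $O(\varrho^{-1/2})+\cO(\tau)$. Hence $\mathcal G\le C+\cO(\tau)$ up to $t^*$.

It follows that the weighted strengths of the $+$-fronts in $(r',r'')$ have signed sum at most $C\varrho^{-1/2}(1+r''-r')$. The other contributions to $W_+(r'')-W_+(r')$ are $O(\varrho^{-3/4}+\varrho^{-1}(r''-r'))$. Now let $\tau\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
\emph{Step 1. Convergence to an $N$-wave.} For $g\in L^1(\R)$, put $a^+(g)=\sup_y\int_{-\infty}^yg$ and $a^-(g)=\sup_y\big(-\int_y^\infty g\big)$. These functionals are $1$-Lipschitz on $L^1$. They are conserved by the Burgers equation in \eqref{burgers0}, and the solution with datum $g$ approaches, in $L^1$, the $N$-wave
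\[
-\frac y{k_\infty s}\,\mathbf 1_{\{-\sqrt{2k_\infty a^+s}<y<\sqrt{2k_\infty a^-s}\}} .
\]
This is Lax's theorem \cite{Lax} for bounded data of compact support, and it extends to $L^1$ by contraction.

Let $W^\varrho$ be the entropy solution of \eqref{burgers} with datum $W_+(\cdot,\varrho)$ at $r=\varrho$, and let $a^\pm_\varrho$ be its invariants in the normalization of \eqref{burgers0}. Put $e_\varrho=\bar\nu(\{r\ge\varrho\})$. By \eqref{stab} and \eqref{tail},
\[
\sup_{r\ge\varrho}\|(W_+-W^\varrho)(r)\|\le e_\varrho\longrightarrow0\qquad(\varrho\to\infty).
\]
Hence $a_\varrho^\pm$ converge to limits $a^\pm$, and $W_+/\sqrt{2\beta}$ approaches the corresponding $N$-wave in $L^1$. Letting $r\to\infty$ in \eqref{WB} gives $|a^+-a_0|\lesssim\delta^{2+\alpha}$. In particular, $a^+>0$.

\emph{Step 2. Symmetry.} Integrate the second equation of \eqref{Weq} over all $t$ and over $r_*<r<\varrho$. By \eqref{tail}, $\int_{r_*}^\varrho r^{-1}\int W_+\dd t\dd r$ is bounded as $\varrho\to\infty$. The inner integral converges to a positive multiple of $a^+-a^-$. Hence $a^+=a^-=:a$. Now \eqref{Nwave} follows from \eqref{press}, since $k_\infty\sqrt{2\beta}=(\gamma+1)M_\infty^4/\beta$.

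\emph{Step 3. The peak value.} Let $\mathsf h(a)=2(\beta a/k_\infty)^{1/2}$, so that the $N$-wave for $W_+$ has height $\mathsf h(a)r^{-1/4}$. Step 1 gives $\liminf r^{1/4}\operatorname{ess\,sup}_tW_+\ge\mathsf h(a)$.

By Oleinik's inequality, the rescaled functions $r^{1/4}W^\varrho(r+r^{1/4}\zeta,r)$ have a uniform one-sided Lipschitz bound for $r\ge2\varrho$. They also converge in $L^1(\mathrm d\zeta)$. Therefore $\limsup r^{1/4}\sup_tW^\varrho\le\mathsf h(a_\varrho^+)$. Integrating \eqref{kato} over $\{t'<t,\ r>\varrho\}$ gives
\[
\int_\varrho^\infty|W_+-W^\varrho|(t,r')\dd r'\le2e_\varrho\qquad\text{for almost every }t.
\]
Fix $\eta>0$. Average the inequality of Lemma \ref{lemol}, with $r''=r$, over $r-\eta r^{1/4}<r'<r$. We obtain
\[
\limsup_{r\to\infty}r^{1/4}\operatorname*{ess\,sup}_tW_+(t,r)\le\mathsf h(a_\varrho^+)+\frac{2e_\varrho}\eta+C\eta .
\]
No exceptional radii arise, because $r\mapsto W_+(\cdot,r)$ is continuous in $L^1_{\rm loc}$. Let $\varrho\to\infty$, and then $\eta\to0$. This shows that $r^{1/4}\operatorname{ess\,sup}_tW_+\to\mathsf h(a)$. The infimum is treated in the same way, by averaging over $(r,r+\eta r^{1/4})$.

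By \eqref{sup} and \eqref{wminus}, the error term in \eqref{press} is $O(r^{-1/2})$ uniformly in $t$. Hence the limit in \eqref{peak} equals $\gamma M_\infty^2\mathsf h(a)/(2\beta)$, which is the stated constant.
\end{proof}

\appendix
\section{Properties of the Linear and Conical Solutions}

\begin{proof}[Proof of Lemma \ref{lemKM}]
The measure $\mathrm dm$ is supported in $[0,L]$, has total mass $O(\delta^2)$, and has integral zero. Hence, for a kernel $h$ on $(0,\infty)$,
\begin{equation}\label{conv}
\|h*\mathrm dm\|_{L^1(\R)}\lesssim\delta^2\Big(\int_0^{2L}|h|+\TV_{(L,\infty)}h\Big).
\end{equation}
In the variable $y=t-r-\xi$, the kernels of $P^\lin$, $r\Theta^\lin-m(t-r)$, $W^\lin_+-f(t-r)$ and $-W_-^\lin$ are, respectively,
\[
\frac1{\sqrt{y(y+2r)}},\qquad\frac{y+r}{\sqrt{y(y+2r)}}-1,\qquad\sqrt{\frac2y+\frac1r}-\sqrt{\frac2y},\qquad\sqrt{\frac y{r(y+2r)}} .
\]
The last two increase from $0$ to $r^{-1/2}$. Thus \eqref{conv} gives the bound for $f$ and all the assertions for $r\ge1$.

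For $r\le1$, \eqref{conv} gives $\|P^\lin(r)\|\lesssim\delta^2\log(2/r)$. The second kernel is positive with integral $r$, and $\|m(\cdot-r)-m\|_{L^1}\lesssim\delta^2r$. Hence $\|(\Theta^\lin-m/r)(r)\|\lesssim\delta^2$.

For $t\ge L$ the wall is a line $r=\mathrm{const}$. On the rest of the wall, integrate first in $t$ for fixed $\xi$, and note that $\mathrm dy/\mathrm dt=1+O(\delta)$. The first two kernels are monotone in $r$, so they are bounded by their values at fixed radii comparable to $\delta$. This gives the same estimates on the wall.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lemTM}]
\emph{Step 1. Shooting.} Start behind a $+$-shock of small size $\sigma>0$ and speed $\xi_0$, with the incoming state ahead of it. There $\vartheta$, $\xi_0-1$ and $\lambda_+-\xi_0$ are all comparable to $\sigma$, and $S=O(\sigma^3)$. For this constant value of $S$, let $v_\pm=\int_{p_\infty}^p\Lambda(p',S)\dd p'\pm\vartheta$. By \eqref{char}, a function of $\xi=r/t$ is a solution if
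\[
(\lambda_\pm-\xi)v_\pm'=-\frac\vartheta\xi\big(1+O(|U|)\big).
\]
We integrate toward smaller $\xi$, as long as $U$ is small and $\lambda_0<\xi<\lambda_+$. Then $v_+'<0<v_-'$ and $2\vartheta=v_+-v_-$. Hence $\vartheta'<0$, $|U'|\lesssim|\vartheta'|$ and $|U|\lesssim\vartheta$.

For $\xi\ge\frac12$, genuine nonlinearity and $|v_-'|\lesssim\vartheta$ give $(\lambda_+-\xi)'\le-\frac9{10}$. Therefore
\[
-(\log\vartheta)'\le\tfrac34\big(C^{-1}\sigma+\xi_0-\xi\big)^{-1}+C .
\]
So the solution reaches $\xi=\frac12$, and $\vartheta_1:=\vartheta(\frac12)$ satisfies $\sigma\lesssim\vartheta_1\lesssim\sigma^{1/4}$.

For $\xi\le\frac12$, as long as $\lambda_0=\beta\tan\vartheta<\xi$, we have
\[
\big(\log(\xi\vartheta)\big)'=-\frac\xi{1-\xi^2}+O(\vartheta/\xi)=O(1).
\]
Thus $\xi\vartheta\asymp\vartheta_1$, and $\vartheta\lesssim\vartheta_1^{1/2}$ stays small. The function $\lambda_0-\xi$ has negative derivative and vanishes at a point $\xi_1\asymp\vartheta_1^{1/2}$. This point depends continuously on $\sigma$ and tends to $0$ with $\sigma$. Hence $\xi_1=\delta$ for some small $\sigma$. Then $\sigma\lesssim\vartheta_1\asymp\delta^2$, and the first two estimates follow.

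\emph{Step 2. Comparison.} On $(\delta,\xi_0)$ we have
\[
(\pm1-\xi)(w^c_\pm)'=-\Theta^c/\xi+e_\pm,\qquad|e|\lesssim|U^c||(U^c)'|+|U^c|^2/\xi,\qquad\int\xi|e|\dd\xi\lesssim\delta^3 .
\]
On $(\delta,1)$, the function $w^\lin(1,\xi)$ satisfies the same equations with $e=0$. It vanishes at $\xi=1$, and $\Theta^\lin=\delta^2\sqrt{1-\xi^2}/(\beta\xi)$. Write $\Delta$ for the difference of the two solutions. The wall condition gives $\delta|\Delta\Theta(\delta)|\lesssim\delta^3$, and
\[
(\xi\Delta\Theta)'=-\frac\xi{1-\xi^2}\,\xi\Delta\Theta+O\Big(\frac{\xi|e|}{1-\xi}\Big).
\]
Hence $|\Delta\Theta|\lesssim\delta^3/(\xi(1-\xi))$.

On $(1-\delta,\xi_0)$ both solutions are $O(\delta^2)$, and by the equation for $w_-$ both $-$ components are $O(\delta^3)$. Integrating that equation from $1-\delta$ toward the wall gives $|\Delta w_-|\lesssim\delta^3(|\log\delta|+1/\xi)$. Since $\Delta w_+=\Delta w_-+2\Delta\Theta$, the last estimate of the lemma follows.
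\end{proof}

\end{document}
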